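\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\title{Uniform dynamical Mordell--Lang for generic endomorphisms of $\mathbb{P}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathscr}
\newcommand{\mg}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $f$ be a generic endomorphism of $\P^n$ of degree $d \geq 2n+3$ in characteristic zero. We show that a hypersurface of degree $D$ contains at most $C D^n$ points of any orbit of $f$, where $C$ depends only on $n$ and $d$. This is a uniform version of the dynamical ``Mordell--Lang'' conjecture for these maps, and it is optimal up to the value of $C$.
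\end{abstract}

\maketitle

\section{Introduction}

The dynamical ``Mordell--Lang'' conjecture of Denis \cite{denis} and Ghioca--Tucker \cite{gt} predicts that an orbit can meet a subvariety in an infinite set only on account of a periodic subvariety. Fakhruddin \cite{fakhruddin} proved it for generic endomorphisms\footnote{See \S\ref{ss:generic}. Over $\C$, a very general endomorphism of degree $d$ is generic.} of $\P^n$: for these, the intersection of an orbit with a hypersurface is always finite. His proof does not bound the size of the intersection. For the two classical theorems on which the conjecture is modelled, uniform bounds are known. They are due to Schmidt \cite{schmidt} for zeros of linear recurrences, and to Dimitrov--Gao--Habegger \cite{dgh}, K\"uhne \cite{kuhne} and Gao--Ge--K\"uhne \cite{ggk} for subvarieties of abelian varieties. In this article we obtain a uniform bound, with the correct order of growth, for generic endomorphisms.

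\begin{thm} \label{thm:main}
For $n \geq 2$ and $d \geq 2n+3$ there is a constant $C = C(n,d)$ with the following property. Let $K$ be an algebraically closed field of characteristic zero and $f$ a generic endomorphism of $\P^n_K$ of degree $d$. Then for every $x \in \P^n(K)$ and every hypersurface $V \subset \P^n_K$, the orbit $O_f(x) = \{f^j(x)\}_{j \geq 0}$ satisfies
\[
|O_f(x) \cap V| \leq C \,(\deg V)^n .
\]
\end{thm}

No genericity is required of $x$ or $V$, which may depend on $f$ in any way. Any $\binom{n+D}{n}-1 \geq D^n/n!$ points lie on a hypersurface of degree $D$, so the bound is attained, up to the constant, by every infinite orbit.

Earlier uniform results concern rather different maps. Bell, Ghioca and Satriano \cite{bgs}, building on \cite{bgt}, bound the intersections of a fixed orbit of an \'etale map with the fibres of a rational map, and conjecture that such a bound holds for all endomorphisms. Theorem \ref{thm:main} gives their conjecture for the maps considered here, with a bound which is moreover independent of the orbit (Corollary \ref{cor:main}). Silverman--Viray \cite{sv} and Ostafe--Sha \cite{os} treat power maps and monomial maps. For preperiodic points there are the recent uniform theorems of Gauthier--Taflin \cite{gauthier-taflin} and Ji--Yap \cite{ji-yap}. We refer to \cite{xie} for more on the conjecture itself.

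As in the case of abelian varieties, points of bounded height and points of large height are handled separately. Let $f_{n,d}$ be the endomorphism whose coefficients are indeterminates, $k_{n,d}$ its field of definition, and $h$ the usual function field height (see \S\ref{ss:heights}). The first of our two ingredients holds in every degree.

\begin{thm} \label{thm:small}
Let $n,d \geq 2$ and $H \geq 1$ be integers. There is a constant $c = c(n,d,H)$ such that if $x \in \P^n(\ov{k_{n,d}})$ and $h(f_{n,d}^j(x)) \leq H$ for $0 \leq j \leq J$, then a hypersurface of degree $D$ contains at most $cD^n$ elements of the set $\{f_{n,d}^j(x)\}_{0 \leq j \leq J}$.
\end{thm}

We prove this by finding a place of bad reduction at which nearly the whole segment reduces to a fixed curve. B\'ezout's theorem on that curve then supplies the exponent $n$.

\smallskip

The second ingredient says that once the height of a point exceeds an explicit threshold, depending only on the genus and degree of its field of definition, the rest of its orbit is in general position.

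\begin{thm} \label{thm:large}
Let $n \geq 2$ and $d \geq 2n+3$. Let $f$ be the endomorphism of $\P^n_{\C(s)}$ given by $n+1$ forms of bidegree $(1,d)$ on $\P^1 \times \P^n$ whose coefficients are algebraically independent over $\Q$. Let $X$ be a smooth connected projective complex curve, $s: X \to \P^1$ a non-constant morphism and $y \in \P^n(\C(X))$. If
\[
\deg y > 2g(X) - 2 + (n+1)\deg s ,
\]
then, for every $D$, no $\binom{n+D}{n}$ of the points $f^j(y)$, $j \geq 1$, lie on a hypersurface of degree $D$.
\end{thm}

Here we degenerate $f$ to a linear map multiplied by a form of degree $d-1$, and control the limit of $X$ by the variational method of Clemens \cite{clemens}, Ein \cite{ein} and Voisin \cite{voisin}. The general plan of studying a generic map through well chosen specialisations is that of \cite{fakhruddin}, but the specialisations are different and we do not use the results of that paper.

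\smallskip

The threshold in Theorem \ref{thm:large} is not uniform, since the field of definition of the starting point is arbitrary. We get around this by observing that a cluster of visits to $V$ confines the starting point to a variety whose complexity is bounded in terms of the length of the cluster. Visits long after the cluster are then governed by Theorem \ref{thm:large}, and visits long before it by Theorem \ref{thm:small}.

The condition $d \geq 2n+3$ comes only from Theorem \ref{thm:large}. We do not prove Theorem \ref{thm:main} in lower degrees, and our methods do not apply to endomorphisms defined over number fields.

\section{Preliminaries}

\subsection{} \label{ss:generic}
Throughout, $n,d \geq 2$. Let $\P^M$ be the projective space of $(n+1)$-tuples $F = (F_0,\dots,F_n)$ of forms of degree $d$ in $x_0,\dots,x_n$, with homogeneous coordinates $\theta = (\theta_0,\dots,\theta_M)$. The endomorphisms form the open set $\Mor_{n,d}$ on which the resultant, a form in $\theta$ of degree
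\[
\rho = (n+1)d^n ,
\]
does not vanish. Put $k_{n,d} = \ov{\Q}(\P^M)$ and let $f_{n,d}$ be the tautological endomorphism over this field. Following \cite{fakhruddin}, an endomorphism over an algebraically closed field $K$ of characteristic zero is \emph{generic} if it is conjugate under $PGL_{n+1}(K)$ to the base change of $f_{n,d}$ by an embedding $k_{n,d} \to K$.

Fix $D$ and a finite set $I$ of non-negative integers. The pairs $(x,V)$, with $V$ of degree $D$, such that the points $f_{n,d}^i(x)$, $i \in I$, are distinct and lie on $V$ form a quasi-projective scheme over $k_{n,d}$. If it has a $K$-point, it has a $\ov{k_{n,d}}$-point. It is therefore enough to prove Theorem \ref{thm:main} for $K = \ov{k_{n,d}}$ and $f = f_{n,d}$.

\subsection{} \label{ss:heights}
Let $K'$ be an extension of $k_{n,d}$ of degree $N$ and let $y \in \P^n(K')$. The norm of the linear form $\sum u_iy_i$ may be scaled so that its coefficients are coprime forms in $\theta$ of a common degree. We write this degree as $N h(y)$. The number $h(y)$ is independent of $K'$ and is the \emph{height} of $y$.

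\begin{defn}
A \emph{test curve} of degree $a$ is a morphism $\P^1_{\C} \to \P^M_{\C}$ of degree $a \geq 1$ whose image lies in no hypersurface defined over $\ov{\Q}$. A \emph{generic line} is a test curve of degree one whose coefficients are algebraically independent over $\Q$.
\end{defn}

A test curve gives an embedding $k_{n,d} \to \C(s)$, and turns $F$ into a tuple of forms $F(s,x)$ of bidegree $(a,d)$. The algebra $K' \otimes_{k_{n,d}} \C(s)$ is the ring of rational functions on a smooth projective curve $X$, possibly disconnected, with a map $s: X \to \P^1$ of degree $N$. Each $y \in \P^n(K')$ defines a morphism $X \to \P^n$, and $\deg y$ denotes the degree of $y^*\mc{O}(1)$. We have
\begin{equation} \label{eq:compare}
\deg y \leq aN h(y), \quad \text{with equality for a generic line.}
\end{equation}
Indeed, by Gauss's lemma, $\deg y$ is the degree in $s$ of the norm form after one has substituted for $\theta$ and removed common factors. A generic line misses all subvarieties of codimension two defined over $\ov{\Q}$, so it produces no common factor.

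For $z \in X$, represent $s$ and $y$ near $z$ by vectors of regular functions without common zeros, and put $e_z(y) = \min_i \ord_z F_i(s,y)$. Then, writing $f = f_{n,d}$,
\begin{equation} \label{eq:degree}
\deg f(y) = d \deg y + aN - \sum_{z \in X} e_z(y) .
\end{equation}
The resultant times a power of any $x_i$ lies in the ideal $(F_0,\dots,F_n)$, so $e_z(y)$ is at most the order of the resultant at $z$. For a generic line we get $\deg f(y) \geq d \deg y - \rho N$, and hence
\begin{equation} \label{eq:growth}
\deg f^j(y) - \rho N \geq d^j(\deg y - \rho N), \qquad h(f^j(y)) - \rho \geq d^j (h(y) - \rho).
\end{equation}
The first inequality also holds on each connected component of $X$, with $N$ the degree of $s$ on that component.

\section{Orbit segments of bounded height}

\subsection{} \label{ss:chains}
In this section we prove Theorem \ref{thm:small}. When two of the forms defining an endomorphism are multiplied by a small parameter, an orbit which stays near the common zeros of the other forms reduces to an orbit of a correspondence on a curve. We begin by studying this correspondence.

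Let $g_0,\dots,g_n$ be complex forms of degree $d$ whose coefficients are algebraically independent over $\Q$. The curve
\[
\Gamma = \{g_2 = \dots = g_n = 0\} \subset \P^n
\]
is smooth and irreducible of degree $d^{n-1}$, and meets neither $\{x_0 = x_1 = 0\}$ nor $\{g_0 = g_1 = 0\}$. Consider the maps $\pi = x_1/x_0$ and $\gamma = g_1/g_0$ from $\Gamma$ to $\P^1$; the second has degree $d^n$. By a \emph{chain} we mean a finite sequence $(u_j)$ of points of $\Gamma$, over some extension of $\C$, such that $\pi(u_{j+1}) = \gamma(u_j)$.

\begin{lem} \label{lem:chains}
Let $u_0,\dots,u_J$ be a chain in $\Gamma(\C)$.
\begin{enumerate}
\item If $\gamma$ is ramified at $u_0$, then $\pi$ is unramified at $u_1,\dots,u_J$.
\item There is a set $E$ of at most three indices, containing $J$, with the following property. Let $L \geq 0$, and call $j \in [0,J]$ \emph{regular} if $[j,j+L] \cap E = \emptyset$. If $j$ is regular, then $\pi$ and $\gamma$ are unramified at $u_j,\dots,u_{j+L}$. If $j, j'$ are regular and $u_j = u_{j'}$, then $u_{j+i} = u_{j'+i}$ for $0 \leq i \leq L$.
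\end{enumerate}
\end{lem}

\begin{proof}
Let $Z_0$ be the set of zeros of $\gamma$ and $Z_\infty$ the set of poles of $\pi$. By genericity these sets are disjoint, both maps are unramified on $Z_0 \cup Z_\infty$, $\pi$ is injective on $Z_0$ and $\gamma$ is injective on $Z_\infty$. (For fixed $\Gamma$, these open conditions hold for a general pair of linear forms and a general pair of forms of degree $d$, by Bertini's theorem and very ampleness.)

Choose $\tau \in \C$ transcendental over the coefficients of the $g_i$, and let $k' \subset \C$ be the algebraic closure of the field generated by the coefficients of $g_0, \tau g_1, g_2, \dots, g_n$. Then $\tau$ is transcendental over $k'$, so $\C$ has a valuation which is trivial on $k'$ and positive on $\tau$. The curve $\Gamma$ and the maps $\pi$ and $\tau\gamma$ are defined over $k'$. Say that a point of $\Gamma(\C)$ is \emph{near} $Z_0$ or $Z_\infty$ if its reduction lies in that set. The ramification points of $\pi$ and $\gamma$, being $k'$-points, are near neither. By the uniqueness in Hensel's lemma, $\pi$ is injective on the points near $Z_0$, and $\gamma$ is injective on the points near $Z_\infty$.

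If $u_j$ is not near $Z_0$, then $\gamma(u_j)$ reduces to $\infty$, so $u_{j+1}$ is near $Z_\infty$. The same is then true of all later points, and (1) follows.

Let $a$ be the first index such that $u_a$ is not near $Z_0$, and let $b$ be the last index such that $u_b = u_{b'}$ for some $b'$ with $a < b' < b$. If either does not exist we set it equal to $J$. Put $E = \{a,b,J\}$. The point $u_j$ is near $Z_0$ for $j<a$ and near $Z_\infty$ for $j > a$, which gives the assertion about ramification.

Let $j < j'$ be regular with $u_j = u_{j'}$. They lie on the same side of $a$. If $j' < a$, then $j' + L < a$, and we conclude by the injectivity of $\pi$ near $Z_0$. If $j > a$, then $j' \leq b$, so $j' + L < b$. By the injectivity of $\gamma$ near $Z_\infty$, each term of $u_{a+1},\dots,u_b$ determines the preceding one. This sequence therefore has period $b - b'$, and passing to the preceding term is a surjective self-map of its finite set of values. That map is then injective, so each term also determines the following one. This proves (2).
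\end{proof}

\begin{lem} \label{lem:irred}
Let $u_0,\dots,u_\ell$ be a chain in which $u_\ell$ is a generic point of $\Gamma$. Then $[\C(u_0,\dots,u_\ell) : \C(u_\ell)] = d^{n\ell}$.
\end{lem}

\begin{proof}
For $\ell \geq 1$ put $w = \gamma(u_0) = \pi(u_1)$. By induction it suffices to show that the finite extensions $\C(u_0)$ and $\C(u_1,\dots,u_\ell)$ of $\C(w)$ are linearly disjoint. At a place of the second field, $(u_1,\dots,u_\ell)$ specialises to a chain in $\Gamma(\C)$. If $\pi$ is unramified at all points of this chain, then $u_1,\dots,u_\ell$ are, one after the other, power series in a local parameter of the $w$-line, so the place is unramified over $\C(w)$. By Lemma \ref{lem:chains} (1), the two extensions thus have no common branch point. The intersection of their Galois closures is unramified over $\P^1$, hence equal to $\C(w)$.
\end{proof}

\subsection{} \label{ss:local}
Let $\mc{O} = \C[[t^{1/\omega}]]$ for some integer $\omega \geq 1$, with maximal ideal $\mg{m}$ and valuation $v$ normalised by $v(t) = 1$. A bar will denote reduction. In this subsection
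\[
f = [\,tg_0, tg_1, g_2, \dots, g_n\,],
\]
where the $g_i$ are forms of degree $d$ over $\mc{O}$ whose reductions are as in \S\ref{ss:chains}. We define $\Gamma$, $\pi$ and $\gamma$ using the $\ov{g}_i$. For a point $y$ over any valued extension field we have:
\begin{equation} \label{eq:back}
\text{if } \ov{f(y)} \in \Gamma, \text{ then } \ov{y} \in \Gamma \text{ and } \pi(\ov{f(y)}) = \gamma(\ov{y}).
\end{equation}
To see this, note that $\Gamma$ misses $\{x_0 = x_1 = 0\}$, so one of the first two coordinates of $f(y)$ has minimal valuation. As these are divisible by $t$, the forms $\ov{g}_2,\dots,\ov{g}_n$ vanish at $\ov{y}$.

\begin{lem} \label{lem:image}
Let $V$ be a hypersurface of degree $D$ over $\C((t^{1/\omega}))$ and suppose that $d^\ell > D$. Then $f^\ell(V)$ is a hypersurface of degree at most $Dd^{(n-1)\ell}$ whose reduction does not contain $\Gamma$.
\end{lem}

\begin{proof}
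The bound on the degree follows from the projection formula. Let $P$ be an equation of $f^\ell(V)$ over $\mc{O}$ with $\ov{P} \neq 0$, and assume that $\ov{P}$ vanishes on $\Gamma$. We work over $\mc{K} = \C(\Gamma)((t^{1/\omega}))$. Let $\eta \in \C(\Gamma)^{n+1}$ represent the generic point of $\Gamma$, choose $\xi \in \C^{n+1}$ with $\ov{P}(\xi) \neq 0$, and let $\Lambda$ be the line joining them. The polynomial $P(\eta + \lambda \xi)$ in $\lambda$ has unit leading coefficient and its constant term has positive valuation, so it has a root of positive valuation. Hence there is a point $y$ of $V \cap f^{-\ell}(\Lambda)$ such that $f^\ell(y)$ reduces to $\eta$.

As $\Lambda \not\subset f^\ell(V)$, this intersection is finite. It is defined over $\mc{K}$, so B\'ezout's theorem gives $[\mc{K}(y):\mc{K}] \leq Dd^{(n-1)\ell}$. On the other hand, by \eqref{eq:back} the reductions of $y,\dots,f^\ell(y)$ form a chain ending at $\eta$. By Lemma \ref{lem:irred}, the residue degree of $\mc{K}(y)/\mc{K}$ is at least $d^{n\ell}$. Thus $d^\ell \leq D$, a contradiction.
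\end{proof}

Different points of an orbit may have the same reduction. We shall count them with the help of the next lemma, which is an instance of the graph transform. An \emph{arc} at $u \in \Gamma(\C)$ is a point $\alpha \in \P^n(\mc{O}[[p]])$ whose reduction modulo $\mg{m}$ identifies the formal disc with the formal germ of $\Gamma$ at $u$.

\begin{lem} \label{lem:arc}
Let $u_0,\dots,u_L$ be a chain in $\Gamma(\C)$ at whose points $\pi$ and $\gamma$ are unramified. There is an arc $\alpha$ at $u_0$ such that every $y \in \P^n(\mc{O})$ with $\ov{f^j(y)} = u_j$ for $0 \leq j \leq L$ is congruent modulo $t^L$ to $\alpha(p)$ for some $p \in \mg{m}$.
\end{lem}

\begin{proof}
If $L = 0$, any arc will do. Otherwise let $\alpha'$ be the arc given by induction for $u_1,\dots,u_L$. Exchanging the indices $0$ and $1$ if necessary, we may assume that $\pi(u_1) \neq \infty$. Use the coordinates $z_i = x_i/x_0$ at $u_1$ and $w_i = g_i/g_0$ at $u_0$, for $1 \leq i \leq n$. The $w_i$ are \'etale coordinates over $\mc{O}$, because $\Gamma$ is a smooth complete intersection and $\gamma$ is unramified at $u_0$. The relation $z = f(w)$ now reads
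\begin{equation} \label{eq:branch}
(w_1,\dots,w_n) = (z_1, tz_2, \dots, tz_n).
\end{equation}
Since $\pi$ is unramified at $u_1$, we can parametrise $\alpha'$ so that $z_1 = \pi(u_1) + p$. Substituting $\alpha'$ in \eqref{eq:branch} defines an arc $\alpha$ at $u_0$. If $y$ is as in the statement, then $f(y) \equiv \alpha'(p) \bmod t^{L-1}$ for some $p \in \mg{m}$. After changing $p$ by a multiple of $t^{L-1}$, these two points have the same coordinate $z_1$. Then \eqref{eq:branch} gives $y \equiv \alpha(p) \bmod t^L$.
\end{proof}

For distinct $y,y' \in \P^n(\mc{O})$, let $\kappa(y,y')$ be the least valuation of a $2 \times 2$ minor of a pair of unimodular vectors representing them. For an arc $\alpha$ we have $\kappa(\alpha(p),\alpha(p')) = v(p-p')$.

\subsection{}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Write $f = f_{n,d}$ and $y_j = f^j(x)$. After decreasing $J$, we may assume that $y_0,\dots,y_J$ are distinct. We may also assume that $J' = J - 2H \geq 0$. Let $V$ have degree $D$ and let $\ell$ be the least integer with $d^\ell > D$, so that $d^\ell \leq dD$ and $\ell \leq D$. We shall prove:
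\begin{quote}
$(*)$ If $0 \leq j_1 < \dots < j_m \leq J'$ are spaced at least $108H$ apart and each $y_{j_i}$ lies on $f^\ell(V)$, then $m \leq 4d^{2n-2}D^n + 12$.
\end{quote}
If $y_j \in V$ then $y_{j+\ell} \in f^\ell(V)$, so $(*)$ shows that $V$ contains at most
\[
108H(4d^{2n-2}D^n + 12) + 2H + D
\]
of the points, as required.

\smallskip

We first choose a place. With $g_0,\dots,g_n$ as in \S\ref{ss:chains}, consider the test curve of degree $2$ given by
\[
F_i = (s-i)(s-i-1)\,g_i \quad (0 \leq i < n), \qquad F_n = s(s-n)\,g_n .
\]
(It is a test curve because its value at $s = \infty$ is $(g_0,\dots,g_n)$.) Let $K'$ be a finite extension of $k_{n,d}$ over which $x$ and $V$ are defined, and let $X$ and $N$ be as in \S\ref{ss:heights}. By \eqref{eq:compare}, $\deg y_j \leq 2HN$ for $j \leq J$.

If $s(z) \notin \{0,\dots,n\}$, then $e_z(y) = 0$ for all $y$. Otherwise exactly two of the $F_i$ vanish at $s(z)$. Let $\omega_z$ be the ramification index of $s$ at $z$ and put $t = s - s(z)$. After renumbering the coordinates, $f$ has the shape considered in \S\ref{ss:local} over the completed local ring $\mc{O} = \C[[t^{1/\omega_z}]]$. Moreover, $e_z(y) = \omega_z$ if $y$ reduces to a point of the corresponding curve $\Gamma$, and $e_z(y) = 0$ if it does not. By \eqref{eq:back}, $e_z(y_j)$ is a non-increasing function of $j$. It follows from \eqref{eq:degree} that
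\[
2H \sum_z e_z(y_{J'}) \ \geq\ \sum_{j=J'}^{J-1} \sum_z e_z(y_j) \ \geq\ \sum_{j=J'}^{J-1} (\deg y_j - \deg y_{j+1} + 2N) \ \geq\ 2HN .
\]
So the set $\Omega = \{z : e_z(y_{J'}) > 0\}$ satisfies $\sum_{z \in \Omega} \omega_z \geq N$.

For $j \neq j'$, the maps $y_j$ and $y_{j'}$ differ on every component of $X$. Counting the zeros of a non-zero minor gives
\[
\sum_{z \in \Omega} \omega_z \,\kappa_z(y_j,y_{j'}) \leq \deg y_j + \deg y_{j'} \leq 4HN,
\]
where $\kappa_z$ is the function $\kappa$ at the place $z$. We can therefore fix $z \in \Omega$ such that $\sum_{i \neq i'} \kappa_z(y_{j_i},y_{j_{i'}}) \leq 4Hm^2$. Put $L = 9Hm$. At least $m/2$ of the indices $i$ satisfy
\begin{equation} \label{eq:apart}
\sum_{i' \neq i} \kappa_z(y_{j_i},y_{j_{i'}}) < L .
\end{equation}
The reductions $u_j$ of the $y_j$ at $z$, for $0 \leq j \leq J'$, form a chain by \eqref{eq:back}. We apply Lemma \ref{lem:chains} (2) to it. Because of their spacing, at most $3(L/(108H) + 1) = m/4 + 3$ of the $j_i$ fail to be regular. Call $i$ \emph{good} if $j_i$ is regular and \eqref{eq:apart} holds. There are at least $m/4 - 3$ good indices.

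\smallskip

We now count the good indices. Let $P$ be an equation of $f^\ell(V)$ over $\mc{O}$ with $\ov{P} \neq 0$, and let $\mu_u$ be the order of vanishing of $\ov{P}|_\Gamma$ at $u$. By Lemma \ref{lem:image},
\[
\sum_{u \in \Gamma(\C)} \mu_u \leq d^{n-1} \cdot Dd^{(n-1)\ell} \leq d^{2n-2}D^n .
\]
To obtain $(*)$ it is thus enough to show that at most $\mu_u$ good indices have $u_{j_i} = u$.

Suppose that $T$ is a set of $\mu_u + 1$ such indices. By Lemma \ref{lem:chains} (2), the chain $u_{j_i},\dots,u_{j_i+L}$ is the same for all $i \in T$. Lemma \ref{lem:arc} gives a single arc $\alpha$ at $u$ and elements $p_i \in \mg{m}$ with $y_{j_i} \equiv \alpha(p_i) \bmod t^L$. By Weierstrass preparation, $P(\alpha(p))$ is a unit times a monic polynomial $Q(p)$ of degree $\mu_u$. Since $P(y_{j_i}) = 0$, we have $v(Q(p_i)) \geq L$. By \eqref{eq:apart}, $v(p_i - p_{i'}) = \kappa_z(y_{j_i},y_{j_{i'}})$ for $i \neq i'$, and every term on the right of Lagrange's identity
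\[
1 = \sum_{i \in T} \frac{Q(p_i)}{\prod_{i' \in T \setminus \{i\}} (p_i - p_{i'})}
\]
has positive valuation. This is absurd.
\end{proof}

\section{Points of large height}

\subsection{}
The idea of the proof of Theorem \ref{thm:large} is to bring $f$ close to a map of the form $G(s,x)Ax$, with $A$ a diagonal matrix. Away from $G = 0$ an orbit then follows $A$, and the $A$-orbit of a point with no zero coordinate is in general position. We arrange that a general point of $G = 0$ is sent to such a point. What has to be shown is that a curve of large degree and small genus must cross $G = 0$ at a sufficiently general point.

This comes from the following lemma, which is proved by the method of \cite{clemens}, \cite{ein} and \cite{voisin}. Logarithmic inequalities of this kind go back to Chen \cite{chen} and Pacienza--Rousseau \cite{pr}, and Abe \cite{abe} has recently obtained related ones over function fields. We include a proof of the version that we need. Put $W = \P^1 \times \P^n$.

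\begin{lem} \label{lem:genus}
Let $G$ and $R$ be complex forms on $W$ of bidegrees $(1,d-1)$ and $(1,d)$, whose coefficients are algebraically independent over $\Q$. Let $\phi = (s,y): X \to W$ be a non-constant morphism from a smooth connected projective complex curve of genus $g$. Let $S \subset X$ be empty if $GR$ vanishes on $\phi(X)$, and the set of points where $G = 0$ and $R \neq 0$ otherwise. Then
\[
(d-2n-2)\deg y \leq 2g - 2 + |S| + (n+1) \deg s .
\]
\end{lem}

\begin{proof}
Write $\delta = \deg y$ and $N = \deg s$. Assume first that $GR$ does not vanish on $\phi(X)$, and let $S'$ be its set of zeros on $X$. Then $|S'| \leq |S| + d\delta + N$.

Let $U$ be the vector space of all pairs of forms of the given bidegrees, and let $\mc{D} \subset U \times W$ be the union of the two universal hypersurfaces. This is a divisor with simple normal crossings. Put $\mc{T} = T_{U \times W}(-\log \mc{D})$. We can spread out $(X,\phi,S')$ over a $\ov{\Q}$-variety which dominates $U$, since $(G,R)$ is a generic point of $U$. By generic smoothness we obtain, over an analytic neighbourhood $B \subset U$ of $(G,R)$, a family of smooth curves $\mc{X}$ and a $B$-morphism $\Phi: \mc{X} \to B \times W$ extending $\phi$, such that $\mc{S} = \Phi^{-1}(\mc{D})_{\mathrm{red}}$ is a disjoint union of $|S'|$ sections. The differential of $\Phi$ gives an exact sequence
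\[
0 \longrightarrow T_{\mc{X}}(-\log \mc{S})|_X \longrightarrow \Phi^*\mc{T}|_X \longrightarrow \mc{N} \longrightarrow 0 ,
\]
where $\mc{N}$ is a coherent sheaf of rank $n$ and
\[
\deg \mc{N} = 2g - 2 + |S'| - (2d-n-2)\delta .
\]

There are two kinds of vector fields tangent to $\mc{D}$ at our disposal. The first come from the action of $GL_2 \times GL_{n+1} \times \mathbb{G}_m^2$ on $U \times W$. The second, at a point lying over $(s,x) \in W$, fix $(s,x)$ and move one of the two forms in the direction
\[
(x_i\mathsf{x}_j - x_j\mathsf{x}_i)\cdot(\text{monomial}) \quad \text{or} \quad (s_0\mathsf{s}_1 - s_1\mathsf{s}_0)\cdot(\text{monomial}),
\]
where $\mathsf{s},\mathsf{x}$ are the variables of the form. These are sections of $\mc{T} \otimes \mc{O}(0,1)$ or $\mc{T} \otimes \mc{O}(1,0)$, and they span the directions in $U$ given by pairs of forms vanishing at $(s,x)$. The two kinds together generate $\mc{T}$ outside $\mc{D}$. Hence there is a generically bijective map to $\mc{N}$ from a sum of $n$ line bundles, each of degree at least $-(\delta+N)$. So $\deg \mc{N} \geq -n(\delta+N)$, and the lemma follows in this case.

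Now assume that one of the two forms, of bidegree $(1,e)$ with $e \geq d-1$, vanishes on $\phi(X)$. Let $U$ be the space of forms of that bidegree and $\mc{D} \subset U \times W$ the universal hypersurface, which is smooth. As before, $\phi$ extends to a family $\Phi: \mc{X} \to \mc{D}$, and the same two kinds of vector fields generate $T_{\mc{D}}$. The cokernel of $T_{\mc{X}}|_X \to \Phi^*T_{\mc{D}}|_X$ has rank $n-1$, so
\[
2g - 2 - (e-n-1)\delta + N \geq -(n-1)(\delta + N).
\]
Thus $(e-2n)\delta \leq 2g-2+nN$, which is stronger than what was claimed.
\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $A$ be a diagonal matrix whose entries $a_0,\dots,a_n$ are distinct primes, and let $\one = (1,\dots,1)$. Choose $G,R$ as in Lemma \ref{lem:genus} and a tuple $\Psi$ of $n+1$ forms of bidegree $(1,d)$, with all the coefficients of $G$, $R$ and $\Psi$ algebraically independent over $\Q$. The coefficients of
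\begin{equation} \label{eq:degenerate}
F(s,x) = G(s,x)Ax + tR(s,x)\one + t^2\Psi(s,x)
\end{equation}
are algebraically independent elements of the field $\mc{K}$ of complex Puiseux series in $t$. This field is algebraically closed and of infinite transcendence degree. We may therefore embed a finitely generated field of definition of $(f,X,s,y)$ in $\mc{K}$ in such a way that $f$ is given by \eqref{eq:degenerate}, and work over $\mc{K}$.

By stable reduction for maps \cite[\S4.2]{fp}, over some $\mc{O} = \C[[t^{1/\omega}]]$ the morphism $(s,y): X \to W$ extends to a flat projective model whose special fibre is a stable map from a connected nodal curve. Let $X_a$ be the normalisations of the components of the special fibre. Let $n_a$ be the number of points of $X_a$ lying over nodes, and let $N_a$ and $\delta_a$ be the degrees of $s$ and $y$ on $X_a$. Then
\[
\sum_a (2g(X_a) - 2 + n_a) = 2g(X) - 2, \qquad \sum_a N_a = \deg s, \qquad \sum_a \delta_a = \deg y .
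\]
By hypothesis, some $a$ satisfies
\[
\delta_a > 2g(X_a) - 2 + n_a + (n+1)N_a .
\]
Stability shows that $X_a$ is not contracted. Since $d \geq 2n+3$, Lemma \ref{lem:genus} applied to $X_a$ gives $|S| > n_a$. So there is a smooth point of the special fibre at which $G$ has an isolated zero and $R$ does not vanish.

The completed local ring of the model at this point is $\mc{O}[[p]]$. Represent $s$ and $y$ by unimodular vectors over this ring, with values $\sigma$ and $u$ at the closed point. The reduction of the series $G(s,y)$ is non-zero and vanishes at $p = 0$. By Weierstrass preparation, for any $\lambda \in \C$ the equation $G(s,y) = \lambda t$ has a solution $p \in \mc{K}$ of positive valuation. At the corresponding point $z \in X(\mc{K})$, the vector $t^{-1}F(s,y)$ reduces to
\[
w = \lambda Au + R(\sigma,u)\one .
\]

We claim that $\lambda$ can be chosen so that $w$ has no zero coordinate and $G(\sigma,A^jw) \neq 0$ for all $j \geq 0$. If $Au$ is not proportional to $\one$, then $w$ moves along a line through $\one$. By Lemma \ref{lem:genus}, the hypersurface $G(\sigma,\cdot) = 0$ contains no line, so only countably many $\lambda$ are excluded. If $Au$ is proportional to $\one$, take $\lambda = 0$. In this case $G(\sigma,A^{-1}\one) = 0$, and since $G$ is generic, the linear forms $G(\cdot,A^{-1}\one)$ and $G(\cdot,A^j\one)$ have no common zero for $j \geq 0$. This proves the claim.

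It now follows by induction from \eqref{eq:degenerate} that the value of $f^j(y)$ at $z$ reduces to $A^{j-1}w$ for every $j \geq 1$. Let $\nu = \binom{n+D}{n}$ and $1 \leq j_1 < \dots < j_\nu$. The determinant formed by evaluating the monomials $x^\beta$ of degree $D$ at the points $A^{j_i-1}w$ is
\[
\prod_\beta w^\beta \cdot \det\bigl((a^\beta)^{j_i-1}\bigr)_{\beta,i} .
\]
The $a^\beta$ are distinct positive real numbers, so this generalised Vandermonde determinant is non-zero. Hence so is the corresponding determinant for the points $f^{j_i}(y)$.
\end{proof}

\section{The uniform dynamical ``Mordell--Lang'' theorem}

\subsection{}
From now on $d \geq 2n+3$, $K = \ov{k_{n,d}}$ and $f = f_{n,d}$. Put $H = \rho+1$ and let $c = c(n,d,H)$ be the constant of Theorem \ref{thm:small}. Fix $D \geq 1$ and set
\[
\nu = \binom{n+D}{n}, \qquad m = \max\{\nu, \lfloor cD^n \rfloor + 1\}, \qquad b = 6n+3 .
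\]
For a finite set $I$ of non-negative integers, let $Y_I \subset \P^n_K$ be the closed set of points $x$ such that the points $f^i(x)$, $i \in I$, lie on some hypersurface of degree $D$. The \emph{span} of $I$ is $\max I - \min I$.

\begin{defn}
Let $I$ have at least $m$ elements and span $\sigma$. We write $I \prec I'$ if $I \subset I'$ and $I'$ contains either $m$ integers greater than $\max I + b\sigma$ or $m$ integers less than $\min I - b\sigma$.
\end{defn}

The two theorems proved above are combined in the following lemma.

\begin{lem} \label{lem:cut}
Suppose that $I \prec I'$, $x \in Y_I$ and $h(x) \geq H$. Then no irreducible component of $Y_I$ through $x$ is contained in $Y_{I'}$.
\end{lem}

\begin{proof}
Let $Y$ be such a component, $i_0 = \min I$ and $\sigma$ the span of $I$. We have $Y_I = f^{-i_0}(Y_{I-i_0})$ and $f$ is finite and flat, so $Y^0 = f^{i_0}(Y)$ is a component of $Y_{I-i_0}$. The latter set is defined by $\nu \times \nu$ minors, which are bihomogeneous of degree at most $\nu D d^\sigma$ both in $\theta$ and in $x$. Since $D < \nu \leq \sigma+1 \leq d^\sigma$, these degrees are at most $Q = d^{3\sigma}$. Also $H \leq Q$, because $\sigma \geq n$.

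We first find a point $y \in Y^0$ with $h(y) \geq H$ which is an isolated solution of a system of equations of bidegree at most $(Q,Q)$. If $Y^0$ is a point, then $y = f^{i_0}(x)$ will do, by \eqref{eq:growth}. Otherwise, some ratio $x_i/x_{i'}$ is non-constant on $Y^0$. Let $Y^1$ be the open subset of $Y^0$ obtained by removing $\{x_{i'} = 0\}$ and the other components of $Y_{I-i_0}$. For all but finitely many $a \in \ov{\Q}^\times$, the equation $\theta_0^H x_i = a\theta_1^H x_{i'}$ cuts out a non-empty divisor on $Y^1$. Intersecting it with $\dim Y^0 - 1$ general hyperplanes defined over $\ov{\Q}$, we get a non-empty finite set, and we let $y$ be one of its points. As $y_i/y_{i'} = a(\theta_1/\theta_0)^H$, restriction to a generic line shows that $h(y) \geq H$.

Next we bound the complexity of $y$. Take a generic line and the curve $X$ attached to $K' = k_{n,d}(y)$. Each connected component $X_a$ of $X$ is mapped by $(s,y)$ birationally onto an irreducible component of a subset of $\P^1 \times \P^n$ defined by forms of bidegree at most $(Q,Q)$. In the Segre embedding $\P^1 \times \P^n$ has degree $n+1$. So, if $N_a$ and $\delta_a$ are the degrees of $s$ and $y$ on $X_a$, B\'ezout's theorem and the genus formula for a plane projection give
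\[
N_a + \delta_a \leq Q_1 := (n+1)Q^n, \qquad 2g(X_a) \leq Q_1^2 .
\]
By \eqref{eq:compare} we have $h(y) \leq Q_1$, and $\delta_a \geq HN_a$ for some $a$. Note that $2Q_1^2 < d^{6n\sigma+3} \leq d^{b\sigma}$.

Choose $x' \in Y$ with $f^{i_0}(x') = y$. We show that $x' \notin Y_{I'}$.

Suppose that $I'$ contains $m$ integers $i > \max I + b\sigma$. On a component with $\delta_a \geq HN_a$, \eqref{eq:growth} gives
\[
\deg f^{b\sigma}(y) \geq d^{b\sigma} > 2Q_1^2 \geq 2g(X_a) - 2 + (n+1)N_a .
\]
Thus Theorem \ref{thm:large} applies to $f^{b\sigma}(y)$. Since $m \geq \nu$, the $m$ points $f^i(x') = f^{i-i_0}(y)$ lie on no hypersurface of degree $D$.

Suppose instead that $I'$ contains $m$ integers less than $i_0 - b\sigma$. For $0 \leq i < i_0 - b\sigma$ we have $h(f^i(x')) < H$, since otherwise \eqref{eq:growth} would give $h(y) \geq d^{b\sigma} > Q_1$. These points $f^i(x')$ are distinct, because the orbit of $y$ is infinite by \eqref{eq:growth}. As $m > cD^n$, Theorem \ref{thm:small} shows that no $m$ of them lie on a hypersurface of degree $D$.
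\end{proof}

\begin{lem} \label{lem:cluster}
If $r \geq m$, then every set $I'$ of $(2b+4)r$ non-negative integers has a subset $I$ with $|I| = r$ and $I \prec I'$.
\end{lem}

\begin{proof}
Choose $I \subset I'$ with $r$ elements and with the least possible span $\sigma$. Any block of $\sigma$ consecutive integers contains fewer than $r$ elements of $I'$, and the interval $[\min I - b\sigma, \max I + b\sigma]$ is covered by $2b+2$ such blocks. So more than $2r$ elements of $I'$ lie outside this interval, and at least $r$ of them lie on the same side of it.
\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \S\ref{ss:generic} we may take $K = \ov{k_{n,d}}$ and $f = f_{n,d}$. Let $V$ have degree $D$. By \eqref{eq:growth}, the indices $j$ with $h(f^j(x)) < H$ form an initial segment, possibly infinite, of the non-negative integers. By Theorem \ref{thm:small}, they account for at most $cD^n$ points of $O_f(x) \cap V$. We discard them and so assume that $h(x) \geq H$.

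Suppose that $I_{n+1}$ is a set of $(2b+4)^{n+1}m$ integers $j$ with $f^j(x) \in V$. Applying Lemma \ref{lem:cluster} repeatedly, we find
\[
I_0 \prec I_1 \prec \dots \prec I_{n+1}, \qquad |I_a| = (2b+4)^a m .
\]
The closed sets $Y_{I_0} \supset \dots \supset Y_{I_{n+1}}$ all contain $x$. By Lemma \ref{lem:cut}, their dimensions at $x$ form a strictly decreasing sequence of $n+2$ integers between $0$ and $n$, which is impossible. For the original point $x$ we conclude that
\[
|O_f(x) \cap V| \leq cD^n + (12n+10)^{n+1}m .
\]
Since $\nu \leq (n+1)D^n$, the right hand side is at most $C(n,d)D^n$.
\end{proof}

\begin{cor} \label{cor:main}
Let $f$ be as in Theorem \ref{thm:main} and let $x \in \P^n(K)$.
\begin{enumerate}
\item An irreducible subvariety of dimension $r < n$ and degree $\delta$ contains at most $C'\delta^{\,n/(n-r)}$ points of $O_f(x)$, where $C'$ depends only on $n$ and $d$.
\item If $\psi$ is a non-constant rational map from $\P^n_K$ to a variety, then the number of points of $O_f(x)$ in a fibre of $\psi$ is bounded independently of the fibre and of $x$.
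\end{enumerate}
\end{cor}

\begin{proof}
By Chardin's bound \cite{chardin}, the Hilbert function in degree $D$ of the subvariety in (1) is at most $\delta\binom{D+r}{r}$. This is less than $\binom{D+n}{n}$ once $D^{n-r} \geq n!\,\delta$, so the subvariety lies on a hypersurface of any such degree, and (1) follows. For (2), we may compose $\psi$ with a map to a projective space, so that it is given by forms of some degree $D$ which are not all proportional. Each fibre then lies on a hypersurface of degree $D$.
\end{proof}

\begin{rem}
The proof is effective: it gives $c(n,d,H) \leq 10^3 H d^{2n-2}$, so one may take $C(n,d) = C_n d^{3n-2}$ with $C_n$ depending only on $n$.
\end{rem}

\end{document}
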